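\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Rem}{Rem}
\newcommand{\ve}{\varepsilon}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\hn}{\widehat{\mathfrak{n}}}
\newcommand{\tP}{\widetilde{\Phi}}
\newcommand{\hx}{\widehat{x}}
\allowdisplaybreaks

\begin{document}
\title{The affine Yangian and the AGT correspondence with matter on $\mathbb{C}^2/\mathbb{Z}_p$}
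\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express the action of the affine Yangian on the cohomology of the moduli spaces of $U(r)$-instantons on $\mathbb{C}^2/\mathbb{Z}_p$ through the fields of weight one and two of a coset vertex algebra. We show that the torus fixed points give an orthogonal basis of a coset module, and that the Ext operator is a primary field of the coset multiplied by a Heisenberg exponential. For all $r$, all $p\geq2$ and generic parameters, this gives the basis conjectured by Belavin--Bershtein--Feigin--Litvinov--Tarnopolsky and proves the AGT relation with fundamental and bifundamental matter.
\end{abstract}
\textbf{keyword}: Yangian, quiver variety, coset vertex algebra, Ext operator, AGT correspondence

\section{Introduction}

The affine Yangian of $\widehat{\mathfrak{sl}}(p)$ is a quantum group with two parameters (Guay \cite{Gu}). By Varagnolo \cite{Va}, it acts on the equivariant cohomology of quiver varieties of cyclic type. It is also related to vertex algebras. Ueda \cite{Ue} maps it to the enveloping algebra of a $W$-algebra by sending each Cartan generator of degree one to
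\begin{equation}\label{shape}
(\text{the zero mode of a field of weight two})+(\text{a one-sided quadratic sum of currents}).
\end{equation}
He does not check relations in the $W$-algebra. He applies the injective Miura map and recognizes \eqref{shape} in a tensor product, where it comes from the coproduct, the edge contraction and the evaluation map. In this article, we use operators of the same form to study the AGT correspondence on $\mathbb{C}^2/\mathbb{Z}_p$.

The AGT correspondence \cite{AGT,Wy} identifies Nekrasov partition functions with conformal blocks. On $\mathbb{C}^2$, the action of the $W$-algebra was constructed by Schiffmann--Vasserot \cite{SV} and Maulik--Okounkov \cite{MO}. Matter fields correspond to the Ext operator of Carlsson--Okounkov \cite{CO}. It was related to vertex operators by Alba--Fateev--Litvinov--Tarnopolsky \cite{AFLT}, Fateev--Litvinov \cite{FL} and Negu\c{t} \cite{Ne1,Ne2}.

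For $\mathbb{C}^2/\mathbb{Z}_p$, Belavin--Feigin \cite{BF} and Nishioka--Tachikawa \cite{NT} proposed to replace the $W$-algebra by
\begin{equation}\label{coset}
\mathrm{Heisenberg}\times\widehat{\mathfrak{sl}}(p)_r\times\frac{\widehat{\mathfrak{sl}}(r)_\kappa\times\widehat{\mathfrak{sl}}(r)_p}{\widehat{\mathfrak{sl}}(r)_{\kappa+p}}.
\end{equation}
The case $r=p=2$ is that of the $N=1$ super Virasoro algebra \cite{BF,BBB}. Belavin--Bershtein--Feigin--Litvinov--Tarnopolsky \cite[Section 1]{BBFLT} predicted that the modules of \eqref{coset} have a basis labelled by $r$-tuples of coloured Young diagrams. It should diagonalize commuting operators and be orthogonal with norms $Z_{\mathrm{vec}}^{-1}$, and the vertex operators should have the factorized matrix elements $Z_{\mathrm{bif}}$. For $r=p=2$, they constructed a different basis, attached to the minimal resolution of $\mathbb{C}^2/\mathbb{Z}_2$, and left the coloured basis as a conjecture. Pedrini--Sala--Szabo \cite{PSS} proved the AGT relations on the minimal resolution for $r=1$. We know of no proof of the prediction for $r,p\geq2$.

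We prove it for all $r\geq1$ and $p\geq2$. Let $\mathcal{A}$ be the commutant of the diagonal $\widehat{\mathfrak{gl}}(r)$ in the tensor product of $V^\kappa(\mathfrak{gl}(r))$ and $rp$ charged free fermions. It is an extension of \eqref{coset}. For $\lambda\in\mathbb{C}^r$ and $\bs\in\mathbb{Z}^r$, it acts on a multiplicity space $\cH_{\lambda,\bs}$. Let $\mathbb{H}_{\lambda,\bs}$ be the sum of the equivariant cohomology groups of the quiver varieties $\mathcal{M}(\bv)$ with framing $\bs\bmod p$, where the equivariant parameters are
\begin{equation}\label{param}
\ve_1=-\frac{K}{p},\qquad \ve_2=1+\frac{K}{p},\qquad \mathsf{a}_a=\lambda_a-a+\bs_a\ve_1,\qquad K=\kappa+r.
\end{equation}
By homogeneity, $\ve_1+\ve_2=1$ is only a normalization. The remaining notation is given in Sections 2 and 3.

\begin{Theorem}\label{A}
Suppose that $K\notin\mathbb{Q}$ and that $\lambda$ is generic. There is a linear isomorphism $\Gamma\colon\mathbb{H}_{\lambda,\bs}\to\cH_{\lambda,\bs}$ with the following properties.
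\begin{enumerate}
\item On the cohomology of each $\mathcal{M}(\bv)$, the Chevalley generator $f_i$ of $\widehat{\mathfrak{sl}}(p)$ acts by the Hecke correspondence up to a sign. The operator $H_j$ in \eqref{H}, which has the form \eqref{shape}, acts by $c_1(\mathcal{V}_j)-c_1(\mathcal{V}_{j-1})$ up to an additive scalar. The $\mathcal{A}$-module $\cH_{\lambda,\bs}$ is irreducible.
\item The images of the fixed point classes are orthogonal for the Shapovalov form. Up to one nonzero constant,
\[
\langle\Gamma[\mu],\Gamma[\mu]\rangle=(-1)^{\frac12\dim\mathcal{M}(\bv)}\,e(T_\mu\mathcal{M}(\bv)).
\]
\item Suppose that the pair $(\lambda,\lambda')$ is generic and that $\sum_a\bs_a=\sum_a\bs'_a$. Let $W$ be the primary field of $\mathcal{A}$ in Definition~\ref{DefW}, and let $\mathsf{J}$ be the Heisenberg current. Up to a nonzero constant, $\Gamma$ identifies the charge-preserving Ext operator $\sW^0$ with
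\[
\widetilde{W}=\exp\Big(-\sum_{n>0}\frac{\mathsf{J}t^{-n}}{n(K+p)}\Big)W.
\]
\item The other components $\sW^\beta$ of the Ext operator are obtained from $\sW^0$ and the modes of $\mathcal{A}$ by the recursion \eqref{other}.
\end{enumerate}
\end{Theorem}

As an application, the Nekrasov functions of linear quivers on $\mathbb{C}^2/\mathbb{Z}_p$ are conformal blocks of $\mathcal{A}$ (Corollary~\ref{AGT}). We do not treat rational $K$, nor Ext operators between framings with different determinants.

The shape of $H_j$ also appears in \cite{Ue}. Indeed, Ueda's edge contraction followed by the evaluation map gives operators of the form \eqref{shape} for the coset $\widehat{\mathfrak{gl}}(n+p)/\widehat{\mathfrak{gl}}(n)$, which is the level-rank dual of \eqref{coset} at $\kappa=n$. As in \cite{Ue}, we recognize $H_j$ after a Miura map to a tensor product of free field modules. We do so with Dunkl operators in place of the coproduct. This includes $p=2$, and it also controls the vertex operator.

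Dunkl operators on coinvariants are due to Arakawa--Suzuki--Tsuchiya \cite{AST}. Their use on Fock spaces is due to Uglov \cite{Ug} and Kodera \cite{Ko2}, and the comparison with quiver varieties in rank one to Nagao \cite{Nag} and Kodera \cite{Ko1}. The relation \eqref{taug} is that of the polynomial representation of a cyclotomic double affine Hecke algebra \cite{BEF}. The main new step is Theorem~\ref{nonsym}, which computes an affine vertex operator between eigenvectors of Dunkl operators.

\section{Quiver varieties of cyclic type and the Ext operator}

We fix $r\geq1$, $p\geq2$ and $K\in\mathbb{C}\setminus\mathbb{Q}$. We call $\lambda\in\mathbb{C}^r$ generic if $\lambda_a-\lambda_b\notin\mathbb{Q}+\mathbb{Q}K$ for $a\neq b$. A pair $(\lambda,\lambda')$ is generic if both members are generic and $\lambda_a-\lambda'_b\notin\mathbb{Q}+\mathbb{Q}K$ for all $a,b$. We write $|\gamma|$ for the sum of the entries of a vector $\gamma$, and $\be_a$ for the unit vectors. A prime marks an object attached to $(\lambda',\bs')$.

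Let $\mathbb{Z}_p$ act on $\mathbb{C}^2$ with weights $(1,-1)$ and on the framing with weights $\bs_a$. The fixed locus in the moduli space of framed torsion free sheaves of rank $r$ on $\mathbb{P}^2$ is the union of the quiver varieties $\mathcal{M}(\bv)$, where $\bv=(\bv_i)_{i\in\mathbb{Z}/p\mathbb{Z}}$. We denote by $\mathcal{V}_i$ the duals of the tautological bundles.

The torus fixed points are the $r$-tuples of partitions $\mu$. The box $\square=(a,j,m)$ in row $j$ and column $m$ of $\mu^a$ has colour $\bs_a+m-j\bmod p$ and content
\[
\chi_\square=\mathsf{a}_a+(m-1)\ve_1+(j-1)\ve_2.
\]
There are $\bv_i$ boxes of colour $i$, and their contents are the weights of $\mathcal{V}_i$.

We also view $\mu$ as the set of occupied sites $(a,\mu^a_j+\bs_a-j+1)$, $j\geq1$. Its charge $\bc=(\bc_1,\dots,\bc_p)$ is defined as follows: among the sites $(a,q)$ with $q\equiv i$, the number $\bc_i$ counts the occupied ones with $q>0$ minus the empty ones with $q\leq0$. Adding a box of colour $i$ moves a particle from some $q\equiv i$ to $q+1$. Hence $\bc$ depends only on $\bv$ and $\bs$.

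Let $\Add_i(\mu)$ and $\Rem_i(\mu)$ be the sets of addable and removable boxes of colour $i$, and set
\[
Y_i(\mu;x)=\frac{\prod_{\square\in\Add_i(\mu)}(x-\chi_\square)}{\prod_{\square\in\Rem_i(\mu)}(x-\chi_\square-1)}.
\]
We put $q_i=e^{\ve_i}$, $V_\mu=\sum_{\square\in\mu}e^{\chi_\square}$ and $V^{\mathrm{fr}}=\sum_ae^{\mathsf{a}_a}$. All the geometry that we need is the following standard computation, which also fixes our conventions.

\begin{Theorem}[\cite{NY}, Section 2; \cite{CO}; \cite{Na}, Section 5]\label{geom}
The vector bundle $\mathrm{Ext}^1(\mathcal{E},\mathcal{E}'(-\ell_\infty))^{\mathbb{Z}_p}$ on $\mathcal{M}(\bv)\times\mathcal{M}(\bv')$ has at $(\mu,\mu')$ the character
\[
\mathcal{N}(\mu,\mu')=\big(q_1q_2V_\mu (V'^{\,\mathrm{fr}})^*+V^{\mathrm{fr}}V_{\mu'}^*-(1-q_1)(1-q_2)V_\mu V_{\mu'}^*\big)^{\mathbb{Z}_p}.
\]
For equal parameters, $\mathcal{N}(\mu,\mu)$ is the tangent space at $\mu$. The fixed points of the $i$-th Hecke correspondence are the pairs $(\mu+\square,\mu)$ with $\square\in\Add_i(\mu)$, and its normal space there is $\mathcal{N}(\mu+\square,\mu)-q_1q_2$.
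\end{Theorem}

Let $\sN(\mu,\mu')$ be the Euler class of $\mathcal{N}(\mu,\mu')$. This polynomial is $Z_{\mathrm{bif}}$, with the mass absorbed in $\lambda'$, and $\sN(\mu,\mu)=Z_{\mathrm{vec}}^{-1}$. We set $d(\mu)=\frac12\dim\mathcal{M}(\bv)$. We have
\[
V^{\mathrm{fr}}-(1-q_1)(1-q_2)V_\mu=\sum_{\text{addable}}e^{\chi}-\sum_{\text{removable}}e^{\chi+1}.
\]
Therefore, for boxes of colour $i$,
\begin{gather}
\sN(\mu+\square,\mu')=Y_i(\mu';\chi_\square+1)\sN(\mu,\mu'),\quad
\sN(\mu,\mu'+\square)=(-1)^{\deg Y_i(\mu)}Y_i(\mu;\chi'_\square)\sN(\mu,\mu'),\label{Nrec}\\
Y_i(\mu+\square;x)=\frac{Y_i(\mu;x)}{(x-\chi_\square)(x-\chi_\square-1)},\qquad d(\mu+\square)=d(\mu)+\deg Y_i(\mu)-1.\label{Yrec}
\end{gather}

For generic $\lambda$, the classes $[\mu]$ form a basis of $\mathbb{H}_{\lambda,\bs}$. We set $b_\mu=[\mu]/\sN(\mu,\mu)$. By localization, the Hecke correspondence weighted by a polynomial $\varphi$ in the class of its tautological line bundle acts by
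\begin{equation}\label{Hecke}
F_i[\varphi]\,b_\mu=\sum_{\square\in\Add_i(\mu)}\varphi(\chi_\square)Y_i(\mu;\chi_\square+1)\,b_{\mu+\square}.
\end{equation}
The numbers $Y_i(\mu;\chi_\square+1)$ are nonzero. Up to signs, these operators and their transposes generate the action of the affine Yangian in \cite{Va}. The Ext operator is the convolution with the Euler class of the Ext bundle:
\[
\sW[\mu']=\sum_\mu\sN(\mu,\mu')\,b_\mu.
\]
We write $\sW=\sum_\beta\sW^\beta$, where $\sW^\beta$ collects the terms with $\bc-\bc'=\beta$.

\section{The coset vertex algebra and its Miura map}

We consider $\widehat{\mathfrak{gl}}(r)$ with the inner product $\kappa\tr(XY)+\tr X\tr Y$, where $\kappa=K-r$. The current $I=\sum_aE_{aa}$ satisfies $[Xt^n,It^{-n}]=nK\tr X$. Let $\hn_+$ be spanned by the $E_{ab}t^n$ with $n>0$, or with $n=0$ and $a<b$. Let $\hn_-$ be the opposite subalgebra. We denote by $M_\lambda$ the Verma module with highest weight vector $|\lambda\rangle$. Its Shapovalov form satisfies $(E_{ab}t^n)^*=E_{ba}t^{-n}$. The word weight always refers to $\mathfrak{gl}(r)$.

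Let $F$ be the Fock space of the fermions $\psi_{a,q},\psi^*_{a,q}$ ($1\leq a\leq r$, $q\in\mathbb{Z}$). Here $\psi_{a,q}$ creates a particle, and the sites $q\leq0$ are occupied in the vacuum. The monomial basis is orthonormal. For $1\leq i,j\leq p$, we set
\[
E^{[j]}_{ab}t^n=\sum_m:\psi_{a,j+p(m-n)}\psi^*_{b,j+pm}:,\qquad
J_{ij}t^n=\sum_{a,m}:\psi_{a,i+p(m-n)}\psi^*_{a,j+pm}:.
\]
The algebra $\mathcal{A}$ is the commutant of the currents $E_{ab}+\sum_jE^{[j]}_{ab}$ in $V^\kappa(\mathfrak{gl}(r))\otimes F$. It contains the currents $J_{ij}-\delta_{ij}I/K$. We set
\[
\mathsf{J}=\sum_iJ_{ii}-pI/K,\qquad f_i=J_{i+1,i}\quad(1\leq i<p),\qquad f_0=J_{1p}t^{-1}.
\]

Let $L^M=\frac1{2K}\sum:E_{ab}E_{ba}:$, and let $L^{[j]}$ be the conformal vector of the fermions with $q\equiv j$. The Goddard--Kent--Olive field \cite{GKO}
\[
\omega^{[j]}=L^M+L^{[j]}-\frac1{2(K+1)}\sum_{a,b}:(E_{ab}+E^{[j]}_{ab})(E_{ba}+E^{[j]}_{ba}):
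\]
lies in $\mathcal{A}$. We define the self-adjoint operator
\begin{equation}\label{H}
H_j=(K+1)\omega^{[j]}_0+\sum_{i<j}\sum_{n>0}J_{ij}t^{-n}J_{ji}t^n+\sum_{i>j}\sum_{n\geq0}J_{ij}t^{-n}J_{ji}t^n.
\end{equation}
The Sugawara construction at level one gives $\sum:E^{[j]}_{ab}E^{[j]}_{ba}:\,=2(r+1)L^{[j]}-:J_{jj}J_{jj}:$. Thus, on vectors of charge $\bc$,
\begin{equation}\label{H2}
H_j=L_0^M+\kappa L_0^{[j]}-\sum_{n,a,b}E_{ab}t^n\,E^{[j]}_{ba}t^{-n}+\sum_{i=1}^p\sum_{n>0}J_{ij}t^{-n}J_{ji}t^n+\sum_{i>j}J_{ij}J_{ji}+\frac{\bc_j^2}2.
\end{equation}

Let $\lambda$ be generic. By Kac--Kazhdan \cite{KK}, a Verma module of noncritical level is irreducible if its highest weight is non-integral on every real coroot. This applies to $M_\lambda$, and to the Verma modules of level $\kappa+p$ with highest weights in $\lambda+\mathbb{Z}^r$. Hence $M_\lambda\otimes F$, which is filtered by the latter, is a direct sum of them.

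Let $\cH_{\lambda,\bs}$ be the space of singular vectors of weight $\lambda+\bs$ in $M_\lambda\otimes F$. It is an $\mathcal{A}$-module, and its Shapovalov form is nondegenerate. We identify it with the part of weight $\lambda+\bs$ of the $\hn_-$-coinvariants, and write $[\xi]$ for the class of $\xi$. Since $M_\lambda$ is free over $U(\hn_-)$, we obtain an isomorphism
\[
\cH_{\lambda,\bs}\xrightarrow{\ \sim\ }F_\bs,\qquad[\,|\lambda\rangle\otimes f\,]\mapsto f,
\]
onto the weight space $F_\bs$, which is a tensor product of $r$ Fock modules of level one. This is our Miura map. We denote by $\cH[\bv]$ the subspace corresponding to the partitions with dimension vector $\bv$. These subspaces are the joint eigenspaces of the charge and the energy.

Next, we define the vertex operator. Let $U$ be spanned by the monomials $u^\gamma=\prod_au_a^{\gamma_a}$ with $\gamma\in\lambda-\lambda'+\mathbb{Z}^r$ and $|\gamma|=|\lambda-\lambda'|$. It is a $\mathfrak{gl}(r)$-module by $E_{ab}=u_a\partial_b$. By the PBW theorem, there are unique maps $\Phi(u)$ from $M_{\lambda'}$ to the completion of $M_\lambda$, linear in $u\in U$, such that
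\[
[Xt^n,\Phi(u)]=\Phi(Xu),\qquad\langle\lambda|\Phi(u^{\lambda-\lambda'})|\lambda'\rangle=1.
\]
Their Shapovalov matrix coefficients between PBW monomials are polynomials in $\lambda$ and $\lambda'$.

\begin{Definition}\label{DefW}
For $|\bs|=|\bs'|$, we define a map $W$ from $\cH_{\lambda',\bs'}$ to the completion of $\cH_{\lambda,\bs}$ by
\[
Wh=[(\Phi(u^{\lambda+\bs-\lambda'-\bs'})\otimes1)h].
\]
\end{Definition}

This is the usual construction of a coset primary field: $W$ is the factor of $\Phi\otimes1$ acting between multiplicity spaces (compare \cite{BFT}). The module $U$ is a symmetric power with a complex exponent, so $W$ is semi-degenerate as in \cite{Wy}. For $r=2$, this is no restriction.

On coinvariants, $\mathsf{J}t^{-n}$ acts as $-\frac{K+p}{K}It^{-n}$ for $n>0$. Hence $\widetilde{W}$ is obtained by replacing $\Phi$ with $\tP=\exp\big(\sum_{n>0}It^{-n}/(nK)\big)\Phi$. The latter is characterized up to a scalar by
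\begin{equation}\label{tP}
[E_{ab}t^n,\tP(u)]=\tP(u_a\partial_bu)+\delta_{ab}\,\delta(n>0)\,\tP(u).
\end{equation}

\section{Dunkl operators on coinvariants}

We set $\mathsf{M}_N=M_\lambda\otimes\mathbb{C}[y_1,\dots,y_N]$ and $z_k=y_k^r$. We say that the exponent $rm+a-1$, where $1\leq a\leq r$, has flavour $a$ and height $m$. This identifies $\mathbb{C}[y_k]$ with $\mathbb{C}^r\otimes\mathbb{C}[z_k]$. We use the following operators.
\begin{itemize}
\item $X^{(k)}$ is the action of $X\in\mathfrak{gl}(r)$ on the $k$-th flavour, and $D_k$ measures the $k$-th height.
\item $S_k^n$ multiplies by $z_k^n$ and then discards negative powers.
\item $P_{kl}$ exchanges two flavours, $s_{kl}$ exchanges $y_k$ and $y_l$, and $s_k=s_{k,k+1}$.
\item $\Omega_k^n=\sum_{a,b}E_{ab}t^n\otimes E^{(k)}_{ba}S_k^n$ and $Z_{kl}=\sum_{n>0}S_k^{-n}S_l^n$.
\end{itemize}
The operators $X(n)=Xt^n+\sum_kX^{(k)}S_k^{-n}$ define actions of $\hn_+$ and $\hn_-$. They are adjoint to each other when the monomials are orthonormal. We set $Q=\mathsf{M}_N/\hn_-\mathsf{M}_N\cong\mathbb{C}[y_1,\dots,y_N]$. Its graded dual is the space of singular vectors of $\mathsf{M}_N$. We define
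\[
x_k=-KD_k+\sum_{n\geq0}\Omega^n_k-\sum_{l\neq k}\frac{z_l}{z_k-z_l}(P_{kl}-s_{kl})+\sum_{l>k}s_{kl},\qquad \tau=z_1s_1s_2\cdots s_{N-1}.
\]

\begin{Lemma}[cf.\ \cite{AST}]\label{rel}
The operators $x_k$ commute with each other and preserve $\hn_-\mathsf{M}_N$. We have $[s_k,x_l]=0$ for $l\neq k,k+1$, and
\[
s_kx_k=x_{k+1}s_k+1,\qquad\tau x_k=x_{k+1}\tau\quad(k<N),\qquad\tau x_N=(x_1+K)\tau.
\]
\end{Lemma}
\begin{proof}
In the variables $t_k=z_k^{-1}$, we have $x_k=t_k\eta_k+\sum_{l>k}s_{kl}$, where
\[
\eta_k=\Big(K\partial_{t_k}+\sum_{n\geq0}\sum_{a,b}\frac{E_{ab}t^n\otimes E_{ba}^{(k)}}{t_k^{n+1}}+\sum_{l\neq k}\frac{P_{kl}}{t_k-t_l}\Big)-\sum_{l\neq k}\frac1{t_k-t_l}s_{kl}.
\]
The bracket is the Knizhnik--Zamolodchikov connection, which is flat and $\mathfrak{S}_N$-equivariant. So the $\eta_k$ commute by Dunkl's theorem \cite{Du}. The stated relations follow from $[\eta_k,t_l]=-s_{kl}$ for $l\neq k$ and $[\eta_k,t_k]=K+\sum_{l\neq k}s_{kl}$.

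It remains to show that, for $m\geq0$,
\[
[x_k,X(-m)]=\sum_{n=0}^{m-1}\sum_{a,b}[E_{ab},X](n-m)\,E^{(k)}_{ba}z_k^n.
\]
We split $[E_{ab},X](n-m)$ into its actions on $M_\lambda$ and on the variables. The term $\sum_n\Omega_k^n$ of $x_k$ gives the action on $M_\lambda$, plus $mz_k^m(\kappa X^{(k)}+\tr X)$. The term $-KD_k$ changes this remainder to $mz_k^m(\tr X-rX^{(k)})$, which is the contribution of $y_k$. The $l$-th divided difference gives $z_l\frac{z_k^m-z_l^m}{z_k-z_l}(X^{(k)}-X^{(l)})P_{kl}$, which is the contribution of $y_l$.
\end{proof}

The divided difference in $x_k$ equals $Z_{kl}(P_{kl}-s_{kl})$. Hence
\begin{equation}\label{xhat}
\hx_k:=x_k+\sum_{n>0}\sum_{a,b}E_{ab}(-n)E^{(k)}_{ba}S_k^{-n}=\sum_{n\in\mathbb{Z}}\Omega^n_k-\kappa D_k+\sum_{l\neq k}Z_{kl}s_{kl}+\sum_{l>k}s_{kl}.
\end{equation}
The operator $\hx_k$ is self-adjoint and induces $x_k$ on $Q$.

From now on, we fix the number $n_a$ of variables of flavour $a$. In other words, we work in the part of $Q$ of weight $\Lambda=\lambda+(n_1,\dots,n_r)$, completed with respect to the total height. If $\alpha\in\mathbb{Z}_{\geq0}^N$ and $\alpha_k$ has flavour $a$ and height $m$, we set
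\begin{equation}\label{spec}
x_k(\alpha)=\lambda_a-a+j-Km,
\end{equation}
where $j-1$ is the number of $l$ of flavour $a$ such that $\alpha_l>\alpha_k$, or $\alpha_l=\alpha_k$ and $l>k$. By genericity, $x_k(\alpha)$ modulo $\mathbb{Z}$ determines $\alpha_k$. If $\alpha_k\neq\alpha_{k+1}$, then $x(s_k\alpha)=s_kx(\alpha)$.

\begin{Lemma}\label{tri}
In $Q$, the element $x_ky^\alpha-x_k(\alpha)y^\alpha$ is a combination of monomials $y^\beta$ such that either $\sum\beta_l^2<\sum\alpha_l^2$, or $\beta$ is a lexicographically larger permutation of $\alpha$. For $b\leq r$, the span $Q^{\geq b}$ of the $y^\alpha$ with $\alpha_1\geq b$ is stable under all $x_k$.
\end{Lemma}
\begin{proof}
We move $E_{ab}$ with $a>b$ from $|\lambda\rangle$ to the polynomial. Then $x_k$ acts on $y^\alpha$ as
\[
\lambda_a-a+1-Km-\sum_{l\neq k}R_{kl}+\sum_{l>k}s_{kl},\qquad
R_{kl}\,y_k^{i}y_l^{j}=\Big(\sum_{j\leq n<i}-\sum_{i\leq n<j}\Big)y_k^{n}y_l^{i+j-n},
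\]
where both sums run over $n\equiv j\bmod r$. For $l>k$ and $\alpha_k>\alpha_l$, the transposition $s_{kl}$ cancels the term $n=j$. So two distinct exponents are exchanged only if the earlier one is smaller. The diagonal terms add up to \eqref{spec}. Every other term moves two exponents closer to each other. Finally, whenever a surviving term lowers $\alpha_1$, the new value is at least $r$.
\end{proof}

\begin{Lemma}\label{first}
Let $\xi\in M_\lambda\otimes\mathbb{C}[y_2,\dots,y_N]$ have weight $\Lambda-\be_a$. Then
\[
(x_1-\Lambda_a+a)[y_1^{a-1}\xi]=\sum_{(b,n):\ E_{ab}t^n\in\hn_+}[y_1^{b-1}z_1^n\,E_{ab}(n)\xi].
\]
\end{Lemma}
\begin{proof}
On vectors whose first height is zero, $s_{1l}-\frac{z_l}{z_1-z_l}(P_{1l}-s_{1l})=\sum_{n\geq0}z_1^nS_l^{-n}P_{1l}$. Hence
\[
x_1(y_1^{a-1}\xi)=\sum_{n\geq0}\sum_by_1^{b-1}z_1^nE_{ab}(n)\xi.
\]
In $Q$, each term with $n=0$ and $b<a$ equals $-[y_1^{a-1}\xi]$. The term with $n=0$ and $b=a$ equals $(\Lambda_a-1)[y_1^{a-1}\xi]$.
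\end{proof}

We need a coherent normalization of the eigenvectors. Since $M_\lambda$ is irreducible, its completion contains a vector $w=|\lambda\rangle+\cdots$ which is fixed by the $E_{a,a+1}$ and by $E_{r1}t$, and killed by the other $E_{ab}t^n\in\hn_+$. For a polynomial $f$, let $\{f\}$ be the component of weight $\Lambda$ of $[w\otimes f]$. We set $g=\{1\}$.

\begin{Lemma}\label{g}
We have $g=\sum_\alpha g_\alpha$, where $g_\alpha\neq0$ has the eigenvalues $x_k(\alpha)$. For a polynomial $\varphi$ of degree $n$, we have $\varphi(x)g=\{\varphi(y)+f\}$ with $\deg f<n$. Moreover,
\begin{gather}
s_k\,\varphi(x)g=\Big(\varphi^{s_k}+\frac{\varphi-\varphi^{s_k}}{x_k-x_{k+1}}\Big)g,\label{sg}\\
\tau\,\varphi(x)g=\varphi(x_2,\dots,x_N,x_1+K)\prod_{a}(x_1-\Lambda_a+a)\,g.\label{taug}
\end{gather}
\end{Lemma}
\begin{proof}
We apply $x_k$ to $\{y^\beta\}$. The elements of $\hn_+$ acting on $w$ contribute $\{y_ky^\beta\}$. The $E_{aa}$ act by scalars, because the total weight is fixed. We move the $E_{ab}$ with $a>b$ to the polynomial. Then all terms other than $\{y_ky^\beta\}$ preserve the degree in $y$. This proves the second assertion, and shows that $\mathbb{C}[x]g$ contains every $\{f\}$.

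If $\alpha$ has the flavour multiplicities $n_a$, then $\{y^\alpha\}$ is $y^\alpha$ plus terms of larger total height. So the component of $g$ in each total height is a cyclic vector for $\mathbb{C}[x]$. The spectrum is simple by Lemma~\ref{tri}, and hence no $g_\alpha$ vanishes.

The vector $g$ is $\mathfrak{S}_N$-invariant. Lemma~\ref{first} gives $(x_1-\Lambda_a+a)\{y_1^{a-1}\}=\{y_1^a\}$, so that $z_1g=\prod_a(x_1-\Lambda_a+a)g$. Now \eqref{sg} and \eqref{taug} follow from Lemma~\ref{rel}.
\end{proof}

In each total height, any function of $\alpha$ is the restriction of a polynomial in $x$. By \eqref{sg}, the operator $1-s_k$ acts as $(x_k-x_{k+1}-1)$ times the divided difference. Therefore
\begin{equation}\label{sym}
\text{if $\textstyle\sum_\alpha\varphi(\alpha)g_\alpha$ is fixed by $s_k$, then $\varphi(s_k\alpha)=\varphi(\alpha)$.}
\end{equation}
We denote by $h_\alpha\in\mathsf{M}_N$ the singular vectors dual to the $g_\alpha$. They satisfy $\hx_kh_\alpha=x_k(\alpha)h_\alpha$, so they are mutually orthogonal.

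\section{The action of the affine Yangian through the coset}

\begin{Theorem}\label{Yangian}
There is a basis $\{G_\mu\}$ of $\cH_{\lambda,\bs}$ such that $\Gamma\colon b_\mu\mapsto G_\mu$ satisfies Theorem~\ref{A} (1).
\end{Theorem}

We prove this theorem in the remainder of the section. We fix a bound on the number of boxes, and take $L$ so large that all sites $q\leq p-pL$ are occupied in every $\mu$ under consideration. Let $F_L\subset F$ be spanned by the monomials in which all sites $q\leq-pL$ are occupied. The other monomials span an $\hn_-$-submodule, so $F_L$ is a quotient of $F$. Replacing $F$ by $F_L$ does not change the spaces $\cH[\bv]$ under consideration.

We set $n_a=\bs_a+pL$ and $N=\sum_an_a$. For a charge $\bc$, we divide $\{1,\dots,N\}$ into consecutive blocks of sizes $N_i=\bc_i+rL$, $1\leq i\leq p$. Let $\mathfrak{S}_\bc$ be the corresponding Young subgroup. We define $\pi_\bc\colon\mathbb{C}[y]\to F_L$ as follows. An exponent of flavour $a$ and height $m$ in the $i$-th block is replaced by $\psi_{a,i+p(m-L)}$. The ordered product of these operators is applied to the state in which exactly the sites $q\leq-pL$ are occupied.

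The map $\pi_\bc$ is $\hn_-$-equivariant. It identifies $\cH[\bv]$ with the sign-coinvariants of $\mathfrak{S}_\bc$ in one homogeneous component of $Q$. In particular, the ring $\mathcal{R}_\bc=\mathbb{C}[x]^{\mathfrak{S}_\bc}$ acts on $\cH[\bv]$.

Each $\mu$ of charge $\bc$ corresponds to one $\alpha=\alpha(\mu)$ which decreases strictly in every block. Let $X_i(\mu)$ be the set of the $x_k(\alpha)$ with $k$ in the $i$-th block. Sorting a block can only raise the lexicographic order. So Lemma~\ref{tri} shows that $\mathcal{R}_\bc$ has simple spectrum on $\cH[\bv]$, given by the points $X(\mu)=(X_1(\mu),\dots,X_p(\mu))$.

\begin{Lemma}\label{dict}
Set $\theta_i=i\ve_1+KL$. For $1\leq i<p$, we have
\[
Y_i(\mu;x+\theta_i)=\frac{\prod_{v\in X_i(\mu)}(x-v+1)}{\prod_{v\in X_{i+1}(\mu)}(x-v)},\qquad
Y_0(\mu;x+\theta_0)=\prod_a(x-\Lambda_a+a)\frac{\prod_{v\in X_p(\mu)}(x+K-v+1)}{\prod_{v\in X_1(\mu)}(x-v)}.
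\]
Let $\square\in\Add_i(\mu)$ with $0\leq i<p$, and set $x=\chi_\square+1-\theta_i$. If $i\neq0$, adding $\square$ moves $x$ from $X_i$ to $X_{i+1}$. If $i=0$, it replaces $x+K\in X_p$ by $x\in X_1$.
\end{Lemma}
\begin{proof}
Suppose that row $j\leq n_a$ of $\mu^a$ has length $\ell$ and gives $v\in X_i(\mu)$. By \eqref{param} and \eqref{spec},
\[
v+\theta_{i-1}=\chi_{(a,j,\ell)}+1,\qquad v-1+\theta_i=\chi_{(a,j,\ell+1)}.
\]
We also have $\theta_p=\theta_0-K$ and $\Lambda_a-a+\theta_0=\chi_{(a,n_a+1,1)}$. If rows $j$ and $j+1$ have the same length, two factors cancel, since $\chi_{(a,j,\ell)}+1=\chi_{(a,j+1,\ell+1)}$. The surviving factors are those of the addable and removable boxes. The last assertion follows from the same formulas.
\end{proof}

Let $\rho$ be $(N_i-1,\dots,1,0)$ in the $i$-th block. Up to a sign, $\pi_\bc(y^\rho)$ does not depend on $L$. We choose the sign of $\pi_\bc$ so that this vector depends only on $\bc$. We set
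\[
\Delta_\bc=\prod(x_k-x_l),\qquad\Delta^+_\bc=\prod(x_k-x_l-1),\qquad\partial_\bc\varphi=\sum_{\sigma\in\mathfrak{S}_\bc}(\varphi/\Delta_\bc)^\sigma,
\]
where the products run over the pairs $k<l$ in a common block. We set $G_\bc=\pi_\bc(x^\rho g)$. The map $\pi_\bc$ kills all polynomials of degree less than $|\rho|$. By Lemma~\ref{g}, $G_\bc$ is therefore the component of weight $\lambda+\bs$ of $[w\otimes\pi_\bc(y^\rho)]$, which does not depend on $L$.

If $\varphi$ is fixed by some $s_k\in\mathfrak{S}_\bc$, then so is $\varphi g$, and $\pi_\bc(\varphi g)=0$. So $\pi_\bc(\varphi g)$ depends only on the antisymmetrization of $\varphi$. Since $\partial_\bc x^\rho=1$, we obtain
\begin{equation}\label{pig}
\pi_\bc(\varphi(x)g)=(\partial_\bc\varphi)\,G_\bc.
\end{equation}
Thus the component of $G_\bc$ in each $\cH[\bv]$ of charge $\bc$ is cyclic for $\mathcal{R}_\bc$. We define $G_\mu\neq0$ as the component of $G_\bc$ with the eigenvalue $X(\mu)$.

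\begin{proof}[The proof of Theorem~\ref{Yangian}]
\emph{The operators $f_i$.} Let $\varphi\in\mathcal{R}_\bc$ and $\xi=\varphi\Delta^+_\bc g$. By \eqref{sg}, $\xi$ is antisymmetric under $\mathfrak{S}_\bc$. By \eqref{pig}, $\pi_\bc(\xi)=|\mathfrak{S}_\bc|\varphi G_\bc$. Let $\tilde\bc$ be the charge after adding a box of colour $i$. Since $f_i$ moves one particle by one site,
\[
f_i\pi_\bc(\xi)=\pm N_i\,\pi_{\tilde\bc}(\xi)\quad(i\neq0),\qquad f_0\pi_\bc(\xi)=\pm N_p\,\pi_{\tilde\bc}(\tau\xi).
\]
We apply \eqref{pig}, and also \eqref{taug} if $i=0$. In $\partial_{\tilde\bc}$, we first sum over the permutations which fix the variable that changes its block. This turns the factors of $\Delta^+_\bc$ without that variable into $|\mathfrak{S}_\bc|/N_i$ times a Vandermonde product, where $N_0=N_p$. For $i\neq0$, we obtain
\[
f_i(\varphi G_\bc)=\pm\Big(\sum_{x\in X_{i+1}}\varphi(\dots,X_i\cup x,X_{i+1}\setminus x,\dots)\frac{\prod_{v\in X_i}(x-v+1)}{\prod_{v\in X_{i+1}\setminus x}(x-v)}\Big)G_{\tilde\bc},
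\]
where the $X_j$ are the blocks of variables for $\tilde\bc$. For $i=0$, the sum is
\[
\sum_{x\in X_1}\varphi(X_1\setminus x,\dots,X_p\cup(x+K))\prod_a(x-\Lambda_a+a)\frac{\prod_{v\in X_p}(x+K-v+1)}{\prod_{v\in X_1\setminus x}(x-v)}.
\]
By Lemma~\ref{dict}, the value of either sum at $X(\nu)$ is
\[
\sum_{\square\in\Rem_i(\nu)}\varphi(X(\nu-\square))\Res_{x=\chi_\square+1}Y_i(\nu;x).
\]
The residue is $Y_i(\nu-\square;\chi_\square+1)$ by \eqref{Yrec}. Since $\varphi$ is arbitrary, $f_i$ acts on the $G_\mu$ as $\pm F_i[1]$.

\emph{The operators $H_j$.} The operator $J_{ij}t^{-n}J_{ji}t^n$ either moves one particle and moves it back, or exchanges two particles with a fermionic sign. Hence, for all $i,j$ and $\xi\in\mathsf{M}_N$,
\[
\sum_{n>0}J_{ij}t^{-n}J_{ji}t^n\,\pi_\bc(\xi)=\pi_\bc\Big(\sum_lD_l\xi-\sum_{k\neq l}Z_{kl}s_{kl}\xi\Big),
\]
where $k$ runs over the $j$-th block and $l$ over the $i$-th block. In the same way, $J_{ij}J_{ji}$ corresponds to $N_i-\sum_{k,l}s_{kl}$ for $i\neq j$. Inside a block, $\pi_\bc s_{kl}=-\pi_\bc$. Also, $\sum_lD_l$ corresponds to $L_0^{[i]}$ plus a function of the charge.

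We now compare \eqref{H2} with \eqref{xhat}. We find that $H_j+\sum_k\hx_k$ acts as $L_0^M+\sum_iL_0^{[i]}$ plus a function of the charge. This is a scalar on $\cH[\bv]$. By Lemma~\ref{dict}, up to a scalar depending on $\bv$, the eigenvalue of $H_j$ on $G_\mu$ is
\[
\sum_{\square\in\mu\text{ of colour }j}\chi_\square-\sum_{\square\in\mu\text{ of colour }j-1}\chi_\square.
\]

\emph{Independence of $L$ and irreducibility.} The addable boxes have distinct contents. So $G_{\mu+\square}$ spans one eigencomponent of $f_iG_\mu$ for $H_{i+1}$. By induction, the line $\mathbb{C}G_\mu$ does not depend on $L$. Neither does $G_\mu$, because $\sum G_\mu=G_\bc$.

The same argument shows that $G_\emptyset$ generates $\cH_{\lambda,\bs}$ under the $f_i$ and $H_j$. An $\mathcal{A}$-submodule is graded by $\bv$, and is stable under these operators and their adjoints. If it is proper, it does not contain $G_\emptyset$. It is then orthogonal to $G_\emptyset$, hence to the whole module, and so it is zero.
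\end{proof}

In particular, every $F_i[\varphi]$ is a combination of the iterated commutators $(\operatorname{ad}H_{i+1})^nf_i$, with coefficients depending only on $\bv$.

\section{Matrix elements of the affine vertex operator}

Let $(\lambda,\lambda')$ be generic, and let $n=(n_a)$ and $n'=(n'_a)$ have the same sum $N$. We write $x_k=x_k(\alpha)$ and $x'_k=x'_k(\alpha')$, and set
\[
B(\alpha,\alpha')=\langle h_\alpha,\tP(u^{\Lambda-\Lambda'})h'_{\alpha'}\rangle,\qquad
\sK=\prod_{k<l}(x_k-x'_l)(x_l-x'_k+1),\qquad C=B/\sK.
\]
By genericity, $\sK\neq0$.

\begin{Theorem}\label{nonsym}
\begin{enumerate}
\item The function $C$ is invariant under permutations of $\alpha$ and under permutations of $\alpha'$.
\item Suppose that $\alpha_1\geq r$ and that $\alpha'$ has an entry $0$. For $\alpha^-=(\alpha_2,\dots,\alpha_N,\alpha_1-r)$, we have
\[
C(\alpha,\alpha')=C(\alpha^-,\alpha')\prod_a(x_1-\Lambda'_a+a)\prod_{l=1}^N\frac{x_1+K-x'_l+1}{x_1-x'_l}.
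\]
\item Up to a nonzero constant, $(\alpha',\alpha)\mapsto C(\alpha,\alpha')$ is the function $C$ of the pair $(\lambda'-(1,\dots,1),\lambda)$.
\item If both $\alpha$ and $\alpha'$ have an entry $0$, then $C(\alpha,\alpha')\neq0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) We set $\zeta_k=z_k/(1-z_k)$ and $\Theta_k=\sum_{n\in\mathbb{Z}}S_k^n$. The operator $\Theta_k$ sends every power of $z_k$ to $1/(1-z_k)$. We also set $(T_k\tP)(u)=\Theta_k\sum_{a,b}E^{(k)}_{ba}\tP(u_a\partial_bu)$. By \eqref{tP} and \eqref{xhat},
\[
[\hx_k,\tP]=(T_k+\zeta_k)\tP.
\]
Let $l=k+1$, $s=s_k$ and $Z=Z_{lk}$. The only term of $\hx_l$ involving $y_k$ is $Zs$. Hence
\[
[\hx_l,[\hx_k,\tP]]=\big((T_k+\zeta_k)(T_l+\zeta_l)+(ZT_l-T_kZ+Z\zeta_l-\zeta_kZ)s\big)\tP.
\]
For $n\geq0$, we have $S_l^{-n}\Theta_l=\Theta_l$ and $\Theta_kS_k^n=\Theta_k$. We also have $Zf=z_k(f-f|_{z_l=z_k})/(z_l-z_k)$. It follows that
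\[
ZT_l=\zeta_kT_l,\qquad T_kZ=T_k(\Theta_l-1-\zeta_l),\qquad Z\zeta_l-\zeta_kZ=\zeta_k(1+\zeta_l).
\]
Therefore the operator $\Psi=[\hx_l,[\hx_k,\tP]]-[\hx_k,\tP]s$ is given by
\[
\Psi=\big(T_kT_l-T_k\Theta_ls+(\zeta_kT_l+\zeta_lT_k+\zeta_k\zeta_l)(1+s)\big)\tP.
\]
We have $u_c\partial_du_a\partial_b=u_au_c\partial_b\partial_d+\delta_{ad}u_c\partial_b$ and $\Theta_k\Theta_lP_{kl}=\Theta_k\Theta_ls$. Thus
\[
\big((T_kT_l-T_k\Theta_ls)\tP\big)(u)=\Theta_k\Theta_l\sum_{a,b,c,d}E^{(k)}_{ba}E^{(l)}_{dc}\,\tP(u_au_c\partial_b\partial_du).
\]
The argument of $\tP$ is symmetric in $a,c$ and in $b,d$. Hence $s\Psi=\Psi=\Psi s$. Since $[\hx_k,\tP]s=s[\hx_l,\tP]$, we obtain
\[
[\hx_l,[\hx_k,\tP]]+[\hx_l,\tP]=\Psi+(1+s)[\hx_l,\tP],\qquad
[\hx_l,[\hx_k,\tP]]+[\hx_k,\tP]=\Psi+[\hx_k,\tP](1+s).
\]
The first operator is fixed by $s$ on the left, and the second on the right. By \eqref{sym},
\begin{align*}
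(x_k-x'_k+1)(x_l-x'_l)B&\quad\text{is invariant under }\alpha\mapsto s\alpha,\\
(x_k-x'_k)(x_l-x'_l+1)B&\quad\text{is invariant under }\alpha'\mapsto s\alpha'.
\end{align*}
Both statements remain true with $\sK$ in place of $B$. This proves (1).

(2) By (1), we may assume that $\alpha'_1=0$. Then $x'_1=\Lambda'_1-1$.

We first make an observation. The action of $\hn_-$ never lowers an exponent, so $[y_1^b\xi]\in Q^{\geq b}$. For $b\leq r$, Lemma~\ref{tri} shows that $Q^{\geq b}$ is spanned by the $g_\beta$ with $\beta_1\geq b$. Hence
\begin{equation}\label{top}
\text{if $\beta_1<r$, then $h_\beta$ has degree at most $\beta_1$ in $y_1$.}
\end{equation}
In particular, $h''=h'_{\alpha'}$ is a singular vector which does not involve $y_1$. We put $\gamma=\Lambda-\Lambda'+\be_1$ and
\[
\xi_a=[y_1^{a-1}\tP(\partial_au^\gamma)h''],\qquad\Xi_a=\sum_{b>a}\xi_b+\zeta_1\sum_{b=1}^r\xi_b.
\]
Then $\Xi_{a-1}=\Xi_a+\xi_a$ and $\Xi_r=z_1\Xi_0$. By \eqref{tP}, every $E_{ab}t^n\in\hn_+$, including those with $a=b$, sends $\tP(\partial_au^\gamma)h''$ to $\gamma_a\tP(\partial_bu^\gamma)h''$. So Lemma~\ref{first} gives $(x_1-\Lambda_a+a)\xi_a=\gamma_a\Xi_a$, that is,
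\begin{equation}\label{Xi}
(x_1-\Lambda_a+a)\,\Xi_{a-1}=(x_1-\Lambda'_a+a+\delta_{a1})\,\Xi_a.
\end{equation}

For $1\leq j\leq N$, we set
\[
\sK_j=\prod_{k=1}^N(x_k-x'_1+1)\prod_{l=2}^N\Big(\prod_{k<l_j}(x_k-x'_l)\prod_{k>l_j}(x_k-x'_l+1)\Big),\qquad l_j=l-\delta(l\leq j).
\]
Then $\sK_1=(x_1-x'_1+1)\sK$. We have $\xi_1=\gamma_1\sum_\beta B(\beta,\alpha')g_\beta$. So the case $a=1$ of \eqref{Xi} yields $\Xi_0=C\sK_1g$, where $C$ acts diagonally on the $g_\beta$.

The polynomial $\sK_j$ is the product of $x_j-x'_{j+1}$ and a polynomial symmetric in $x_j,x_{j+1}$. By \eqref{sg}, $s_j$ replaces this factor by $x_{j+1}-x'_{j+1}+1$. Thus $s_j\sK_jg=\sK_{j+1}g$. By (1), $C$ commutes with $\mathfrak{S}_N$. It follows that
\[
\Xi_r=\tau s_{N-1}\cdots s_1\,\Xi_0=\tau(C\sK_Ng).
\]
We combine \eqref{Xi} for all $a$, apply \eqref{taug}, and take the coefficient of $g_\alpha$. We note that $x(\alpha^-)=(x_2,\dots,x_N,x_1+K)$. The factor $\prod_a(x_1-\Lambda_a+a)$ is nonzero because $\alpha_1\geq r$, and it cancels. We obtain
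\[
C(\alpha,\alpha')\,\sK_1(x(\alpha))=(x_1-x'_1+1)\prod_{a\geq2}(x_1-\Lambda'_a+a)\;C(\alpha^-,\alpha')\,\sK_N(x(\alpha^-)).
\]
Now (2) follows from
\[
\frac{\sK_1(x(\alpha))}{\sK_N(x(\alpha^-))}=\frac{(x_1-x'_1+1)\prod_{l\geq2}(x_1-x'_l)}{\prod_{l\geq1}(x_1+K-x'_l+1)}.
\]

(3) The adjoint of \eqref{tP} is
\[
[E_{ab}t^n,\tP(u)^*]=\tP(-\partial_au_bu)^*+\delta_{ab}\,\delta(n\geq0)\,\tP(u)^*.
\]
The operators $-\partial_a$ and $u_a$ satisfy the same relations as $u_a$ and $\partial_a$. Since no exponent is an integer, this substitution identifies $u^\gamma$ with a nonzero multiple of $u^{-\gamma-(1,\dots,1)}$. Subtracting $1$ from the action of each $E_{aa}$ on $M_{\lambda'}$ changes $\delta(n\geq0)$ into $\delta(n>0)$. So $\tP^*$ is a nonzero multiple of the operator $\tP$ of the pair $(\lambda'-(1,\dots,1),\lambda)$. The shift lowers every $x'_k$ by $1$ and preserves $h'_{\alpha'}$. The polynomial $\sK$ is invariant under $(x,x')\mapsto(x'-1,x)$. This proves (3).

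(4) By (1)--(3), we can lower all heights to zero, multiplying $C$ by nonzero factors. In height zero, $C$ is a single number $C_{n,n'}$. We have $C_{0,0}=1$.

Suppose that $\alpha_1=a-1$ and $\alpha'_1=0$. By \eqref{top}, $\langle h_\alpha,\Xi_a\rangle=0$. By \eqref{Xi} for the indices less than $a$, the number $B(\alpha,\alpha')$ is a nonzero multiple of
\[
\langle h_\alpha,\Xi_{a-1}\rangle=\langle h_\alpha,\xi_a\rangle=\gamma_a\langle h^\flat,\tP(u^{\gamma-\be_a})h''\rangle,
\]
where $h^\flat$ is the coefficient of $y_1^{a-1}$ in $h_\alpha$. It is a singular vector by \eqref{top}. By Lemma~\ref{tri}, as $\alpha$ and $\alpha'$ vary, $h^\flat$ and $h''$ run through bases of the singular vectors of height zero with multiplicities $n-\be_a$ and $n'-\be_1$.

Hence adding $(\be_a,\be_1)$ to $(n,n')$ does not affect whether $C_{n,n'}$ vanishes. By (3), neither does adding $(\be_1,\be_b)$. Adding both and removing $(\be_1,\be_1)$ amounts to adding $(\be_a,\be_b)$. So $C_{n,n'}\neq0$ by induction on $N$.
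\end{proof}

\section{The Ext operator and the vertex operator for the coset}

\begin{proof}[The proof of Theorem~\ref{A}]
Part (1) is Theorem~\ref{Yangian}. Let $\{h_\mu\}$ be the basis of $\cH_{\lambda,\bs}$ dual to $\{G_\mu\}$. We first show that, under the assumptions of (3), there is $c\neq0$ such that
\begin{equation}\label{main}
\langle h_\mu,\widetilde{W}h'_{\mu'}\rangle=c\,(-1)^{d(\mu')}\,\sN(\mu,\mu')\qquad\text{whenever }\bc=\bc'.
\end{equation}
It is enough to do so for a bounded number of boxes. We take $L$ as in Section 5.

For arbitrary charges of $\mu$ and $\mu'$, we set
\[
\Pi(\mu,\mu')=\prod_{i<j}\ \prod_{v\in X_i,\,v'\in X'_j}(v-v')\prod_{v\in X_j,\,v'\in X'_i}(v-v'+1),\qquad
\mathsf{B}(\mu,\mu')=C(\alpha(\mu),\alpha(\mu'))\,\Pi(\mu,\mu').
\]
We add a box of colour $i$ to $\mu$, and take $x$ as in Lemma~\ref{dict}. If $i\neq0$, then $C$ does not change, and $\Pi$ is multiplied by $\prod_{X'_i}(x-v'+1)/\prod_{X'_{i+1}}(x-v')$. If $i=0$, then $C$ changes as in Theorem~\ref{nonsym} (2), and $\Pi$ is multiplied by
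\[
\prod_{j>1}\prod_{v'\in X'_j}(x-v')\Big/\prod_{j<p}\prod_{v'\in X'_j}(x+K-v'+1).
\]
In both cases, Lemma~\ref{dict} gives
\[
\mathsf{B}(\mu+\square,\mu')=Y_i(\mu';\chi_\square+1)\,\mathsf{B}(\mu,\mu').
\]
The transposition in Theorem~\ref{nonsym} (3) multiplies $\Pi$ by $(-1)^{N^2-\sum_jN_jN'_j}$, and lowers the contents of $\mu'$ by $1$. Hence
\[
\mathsf{B}(\mu,\mu'+\square)=(-1)^{N_i-N_{i+1}}Y_i(\mu;\chi'_\square)\,\mathsf{B}(\mu,\mu').
\]
By Lemma~\ref{dict}, $\deg Y_i(\mu)=N_i-N_{i+1}+r\delta_{i0}$. Comparing with \eqref{Nrec}, we obtain
\begin{equation}\label{BN}
\mathsf{B}(\mu,\mu')=(-1)^{r\bv'_0}\,\mathsf{B}(\emptyset,\emptyset)\,\sN(\mu,\mu').
\end{equation}
Here $\mathsf{B}(\emptyset,\emptyset)\neq0$ by Theorem~\ref{nonsym} (4).

Now let $\bc=\bc'$. The functional $\langle h_\mu,\cdot\rangle$ factors through $M_\lambda\otimes F_L$, so $h_\mu$ lies in this subspace. By \eqref{pig},
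\begin{equation}\label{hmu}
\pi_\bc^*h_\mu=\sum_{\sigma\in\mathfrak{S}_\bc}\frac{h_{\sigma\alpha}}{\Delta_\bc(x(\sigma\alpha))},\qquad\alpha=\alpha(\mu).
\end{equation}
We have $\pi_\bc\pi_\bc^*=|\mathfrak{S}_\bc|$, and $C$ is symmetric. So the left hand side of \eqref{main} is $C\cdot\partial_\bc\partial'_\bc\sK/|\mathfrak{S}_\bc|$.

The factors of $\sK$ coming from two different blocks give $\Pi$. For degree reasons, the factors inside a block of size $m$ may be replaced by $\prod_{k\neq l}(x_k-x'_l)$. By Cauchy's determinant, $\partial_\bc\partial'_\bc$ sends this product to $(-1)^{m(m-1)/2}m!$. Thus
\[
\langle h_\mu,\widetilde{W}h'_{\mu'}\rangle=(-1)^{\sum_jN'_j(N'_j-1)/2}\,\mathsf{B}(\mu,\mu').
\]
Adding a box of colour $i$ to $\mu'$ changes $r\bv'_0+\sum_jN'_j(N'_j-1)/2$ by $r\delta_{i0}+N'_{i+1}-N'_i+1$. By \eqref{Yrec}, this has the same parity as the change of $d(\mu')$. So \eqref{main} follows from \eqref{BN}.

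(2) The $h_\mu$ are orthogonal by \eqref{hmu}, because the $h_\alpha$ are. We take $\bs'=\bs$ in \eqref{main}, so that $c=\langle h_\emptyset,\widetilde{W}h'_\emptyset\rangle$, and let $\lambda'$ tend to $\lambda$. By construction, the vectors $h'_\mu$ are rational in $\lambda'$ and regular at generic points. At $\lambda'=\lambda$, the vector $u^0$ is invariant, so $\Phi(u^0)$ is the identity. The exponential in $\widetilde{W}$ acts as $1$ between vectors of equal energy. Hence
\[
\langle h_\mu,h_\mu\rangle=c_0(-1)^{d(\mu)}\sN(\mu,\mu),\qquad c_0=\langle h_\emptyset,h_\emptyset\rangle\neq0.
\]
It follows that $\Gamma[\mu]=\sN(\mu,\mu)G_\mu=c_0^{-1}(-1)^{d(\mu)}h_\mu$. This proves (2).

(3) The operator $\widetilde{W}$ preserves the charge. By \eqref{main} and the last formula,
\[
\widetilde{W}\,\Gamma[\mu']=\frac{c}{c'_0}\sum_{\mu:\ \bc=\bc'}\sN(\mu,\mu')\,G_\mu=\frac{c}{c'_0}\,\Gamma\sW^0[\mu'].
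\]

(4) We use a residue argument in the spirit of \cite{Ne1}. Suppose that $l=\beta_{i+1}-\beta_i-1\geq0$, and set $\beta^+=\beta+\be_i-\be_{i+1}$, where the indices are taken modulo $p$. We claim that
\begin{equation}\label{other}
\sW^\beta=F_i[\chi^l]\,\sW^{\beta^+}+\sW^{\beta^+}F_i[(1-\chi)^l].
\end{equation}
If $\bc-\bc'=\beta$, then $(x-1)^lY_i(\mu;x)/Y_i(\mu';x)$ has degree $-1$, and its finite residues add up to $1$. We multiply this identity by $\sN(\mu,\mu')$. By \eqref{Nrec}--\eqref{Hecke}, the poles coming from $\Rem_i(\mu)$ give the first term of \eqref{other}. The same formulas yield
\[
F_i[\varphi][\mu']=-(-1)^{\deg Y_i(\mu')}\sum_{\square\in\Add_i(\mu')}\varphi(\chi'_\square)\Res_{x=\chi'_\square}Y_i(\mu';x)^{-1}\,[\mu'+\square].
\]
So the poles coming from $\Add_i(\mu')$ give the second term.

Finally, $|\beta|=0$ because $|\bs|=|\bs'|$. If $\beta\neq0$, some entry is smaller than the maximum by at least two. By steps $\beta\mapsto\beta^+$, we carry a maximal entry cyclically to the left until it meets such an entry. The next step lowers $\sum_j\beta_j^2$. Hence $\beta=0$ is reached after finitely many steps.
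\end{proof}

We conclude with the AGT relation for linear quivers. We take $\bs=0$ and weights $\lambda^{(0)},\dots,\lambda^{(n+1)}$ whose consecutive pairs are generic. Let $W_i$ be the primary field from $\cH_{\lambda^{(i)},0}$ to $\cH_{\lambda^{(i-1)},0}$, and set $m_i=|\lambda^{(i-1)}-\lambda^{(i)}|$. Let $D$ be the energy above the highest weight vector $|\emptyset\rangle=|\lambda^{(i)}\rangle\otimes|0\rangle$.

\begin{Corollary}\label{AGT}
As formal power series in $\mathsf{q}_1,\dots,\mathsf{q}_n$, we have
\[
\sum_{\mu_1,\dots,\mu_n}\frac{\prod_{i=1}^{n+1}\sN(\mu_{i-1},\mu_i)}{\prod_{i=1}^n\sN(\mu_i,\mu_i)}\prod_{i=1}^n\mathsf{q}_i^{|\mu_i|/p}
=\prod_{1\leq i\leq j\leq n}(1-\mathsf{q}_i\cdots\mathsf{q}_j)^{-\frac{m_i}{p\ve_1\ve_2}}\;
\langle\emptyset|W_1\mathsf{q}_1^DW_2\cdots\mathsf{q}_n^DW_{n+1}|\emptyset\rangle.
\]
Here $\mu_0=\mu_{n+1}=\emptyset$, and each $\mu_i$ runs over the $r$-tuples of partitions with equally many boxes of every colour.
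\end{Corollary}
\begin{proof}
For $\bs=0$, these are the partitions of charge zero, and $\langle\emptyset|\widetilde{W}_i|\emptyset\rangle=1$. By Theorem~\ref{A} (3), the left hand side is $\langle\emptyset|\widetilde{W}_1\mathsf{q}_1^D\cdots\mathsf{q}_n^D\widetilde{W}_{n+1}|\emptyset\rangle$. We move the exponentials to the left, using $[\mathsf{J}t^k,W_i]=-\frac{pm_i}{K}W_i$. Passing $W_i$, the exponential of $\widetilde{W}_{j+1}$ produces $(1-\mathsf{q}_i\cdots\mathsf{q}_j)^{pm_i/(K(K+p))}$. The assertion follows from $K(K+p)=-p^2\ve_1\ve_2$.
\end{proof}

For $n=1$, this identifies the partition function of the $U(r)$ theory with $2r$ fundamental hypermultiplets on $\mathbb{C}^2/\mathbb{Z}_p$, in the sector of charge zero, with a four-point block of the coset.

\end{document}
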